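\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{question}[thm]{Question}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ca}{\curvearrowright}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Neshveyev--St\o rmer rigidity for arbitrary mixing actions of groups with deformable normal subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove a dichotomy for every free mixing action $\G\ca X$ of every icc group. Either the inclusion $L(\G)\subset L^\infty(X)\rtimes\G$ determines the action up to conjugacy, or $\G$ has an infinite normal subgroup whose strongly ergodic actions admit no nontrivial deformation by cocycles. This answers the mixing case of the extended Neshveyev--St\o rmer question of Chifan and Das for a class of groups that is closed under extensions and subdirect products. The class contains the faithful minimal nonelementary groups of tree automorphisms, Thompson's group $T$, and amenable groups such as the Basilica group. Nothing is assumed about the rate or the order of mixing. The proof does not go through uniqueness of Cartan subalgebras, which fails within the class.
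\end{abstract}

\section{Introduction}

The construction of Murray and von Neumann turns a free ergodic probability measure preserving (pmp) action $\G\ca X$ of a countably infinite group into a II$_1$ factor $L^\infty(X)\rtimes\G$. The factor alone can forget nearly everything: it is hyperfinite whenever $\G$ is amenable. One therefore asks what is retained by the factor together with one of its canonical subalgebras. The position of $L^\infty(X)$ records exactly the orbit equivalence relation. The position of $L(\G)$ is much less understood.

Neshveyev and St\o rmer conjectured that $L(\G)\subset L^\infty(X)\rtimes\G$ determines every weakly mixing action of an abelian group \cite{NS02}. Chifan and Das raised the corresponding problem for icc groups, where the inclusion is an irreducible subfactor.

\begin{question}[{\cite[Question 1.1]{CD19}}]\label{q}
Which free ergodic pmp actions $\G\ca X$ of icc groups are determined, up to conjugacy, by the isomorphism class of the inclusion $L(\G)\subset L^\infty(X)\rtimes\G$?
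\end{question}

Positive answers have come from two sources. The first is special structure of the action: Popa treated clustering actions, such as Bernoulli shifts \cite{Po04}, Boutonnet treated mixing Gaussian actions \cite{Bo12}, and Chifan and Das treated nontrivial mixing extensions of free distal actions \cite{CD19}. The second is uniqueness of the Cartan subalgebra, which suffices by \cite[Theorem 4.5]{CD19}. It holds, for example, for all free ergodic actions of nonelementary hyperbolic groups \cite{PV11,PV12} and for Bernoulli actions of nonamenable groups \cite{Zh26}.

Chifan and Das singled out mixing actions as one of the two basic cases left open, and they expected a positive answer. The difficulty is that mixing controls correlations of two functions, whereas the relation $[u_gau_g^*,a']=0$, which distinguishes the group unitaries inside $L(\G)$, involves four. In this paper we settle the mixing case for a large class of groups, using two-fold mixing only. The class is described by the following notion.

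Recall that a trace preserving action $\Sigma\ca^\rho(D,\tau)$ on a tracial von Neumann algebra is \emph{strongly ergodic} if every bounded sequence with $\|\rho_s(d_n)-d_n\|_2\to0$ for all $s$ satisfies $\|d_n-\tau(d_n)\|_2\to0$. A \emph{cocycle} is a map $c:\Sigma\to\mathcal U(D)$ with $c(ss')=c(s)\rho_s(c(s'))$.

\begin{defn}\label{deformable}
A countable group $\Sigma$ is \emph{deformable} if there are a strongly ergodic action $\Sigma\ca(D,\tau)$ and cocycles $(c_t)_{t\in[0,1]}$ such that $c_0=1$, each map $t\mapsto c_t(s)$ is $\|\cdot\|_2$-continuous, and
$$\limsup_{t\to0}\ \sup_{s\in\Sigma}\|c_t(s)-\tau(c_t(s))\|_2>0.$$
We denote by $\cD$ the class of countably infinite icc groups all of whose nontrivial normal subgroups are deformable.
\end{defn}

For instance, $\Sigma$ is deformable if it has an unbounded $1$-cocycle into a nonamenable representation, or if it maps onto the infinite dihedral group (Proposition \ref{sources}). The algebra $D$ is allowed to be finite dimensional.

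\begin{thm}\label{main}
Let $\G\in\cD$, let $\G\ca X$ be any free mixing pmp action, and let $\La\ca Y$ be any free ergodic pmp action. Suppose that $\Theta:L^\infty(X)\rtimes\G\to L^\infty(Y)\rtimes\La$ is a $\ast$-isomorphism with $\Theta(L(\G))=L(\La)$. Then there are a unitary $y\in L(\La)$, a character $\chi$ of $\G$ and an isomorphism $\delta:\G\to\La$ such that
$$y\Theta(L^\infty(X))y^*=L^\infty(Y),\qquad y\Theta(u_g)y^*=\chi(g)v_{\delta(g)}\quad(g\in\G),$$
where $u_g$ and $v_\la$ denote the canonical unitaries. In particular, the two actions are conjugate.
\end{thm}

The theorem also describes all automorphisms of the inclusion, in the form predicted for abelian groups in \cite[Section 4]{NS02}. The next result indicates its range.

\begin{cor}\label{examples}
The class $\cD$ is closed under extensions, and it contains every countably infinite group that is residually in $\cD$. In particular, it is closed under direct sums and wreath products. It contains the following groups, so Theorem \ref{main} applies to all of their free mixing actions.
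\begin{enumerate}
\item Every countable group acting faithfully and minimally, without a fixed end, on a tree with at least three ends. Examples are the Baumslag--Solitar groups $BS(m,n)$ with $2\le|m|<|n|$.
\item Thompson's group $T$.
\item Every icc group with positive first $\ell^2$-Betti number.
\item Every countably infinite group $\G$ that acts faithfully on $\bigoplus_{\G_0}\operatorname{Hom}(\G_0,\mathbb R)$, where $\G_0$ runs over the finite index normal subgroups. An example is the Basilica group.
\end{enumerate}
\end{cor}

The Basilica group is amenable \cite{BV05}, so its mixing actions are classified by irreducible subfactors of the hyperfinite II$_1$ factor. There are also nonamenable groups in $\cD$ for which Cartan subalgebras are not unique, and the conclusion of Theorem \ref{main} fails if mixing is replaced by weak mixing; see the final remarks.

Theorem \ref{main} follows from a result that holds for all groups.

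\begin{thm}\label{structure}
Let $M=L^\infty(X)\rtimes\G=L^\infty(Y)\rtimes\La$ arise from free ergodic pmp actions of countably infinite groups. Assume that $L(\G)=L(\La)$ and that $\G\ca X$ is mixing. Then there is a normal subgroup $\Sigma\lhd\G$ which is not deformable and satisfies $L^\infty(Y)\prec_M L^\infty(X)\rtimes\Sigma$.
\end{thm}

Here is an outline of the proof. Put $B=L^\infty(Y)$. A unitary representation $V$ of $\G$ gives an $M$-bimodule $L^2(M)\otimes V$. We call $V$ admissible if this bimodule is generated by $B$-central vectors lying in $\ell^2(\G)\otimes V$. Admissibility passes to tensor products and, thanks to mixing, to ultraproducts. Consequently $\ell^2(\G/\Sigma)$ is admissible, where $\Sigma$ is the common kernel of the admissible representations (Theorem \ref{kernel}). This gives the intertwining.

Mixing also converts arbitrary almost $B$-central vectors into admissible representations (Lemmas \ref{tight} and \ref{far}). After we adjoin a strongly ergodic action of $\Sigma$, this makes the asymptotic commutant of $B$ orthogonal to the enlarged group algebra. A zero-one law follows: a small deformation moves a unitary of the group algebra that normalizes $B$ either almost to a multiple of itself or almost to an orthogonal vector. Continuity excludes the second option, so $\Sigma$ has no deformation.

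Locating $B'\cap M^\omega$ in order to compare Cartan subalgebras is an idea of Popa \cite{Po04}, developed further in \cite{Io10,Bo12}. Those papers use the independence properties of Bernoulli and Gaussian actions, which are replaced here by the representation theory of Section \ref{adm}. The use of mixing as a compactness property, and the convexity argument in Section \ref{rig}, go back to \cite{Po03}. The deformations are modelled on the Gaussian ones of \cite{PS09,Si10}.

We do not settle the mixing case of Question \ref{q} for all icc groups. For example, our results do not decide it for property (T) groups or for lamplighter groups.

\section{Preliminaries and two consequences of mixing}

\subsection{Intertwining and conjugacy}

For subalgebras $B,P$ of a II$_1$ factor $M$, Popa's relation $B\prec_MP$ holds if and only if $B'\cap\langle M,e_P\rangle$ contains a nonzero projection of finite trace \cite[Theorem 2.1]{Po03}. We use the following published results.

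\begin{thm}[{\cite[Theorem A.1]{Po01}}]\label{popa}
If $A,B$ are Cartan subalgebras of a II$_1$ factor $M$ and $B\prec_MA$, then $A$ and $B$ are unitarily conjugate.
\end{thm}

\begin{thm}[{\cite[Theorems 2.8 and 4.5]{CD19}}]\label{cd}
Let $M=L^\infty(X)\rtimes\G=L^\infty(Y)\rtimes\La$ arise from free ergodic pmp actions, with $L(\G)=L(\La)$.
\begin{enumerate}
\item If $\G\ca X$ is mixing, so is $\La\ca Y$.
\item If $\G$ is icc and $L^\infty(X)$, $L^\infty(Y)$ are unitarily conjugate in $M$, then the conclusion of Theorem \ref{main} holds for $\Theta=\mathrm{id}$.
\end{enumerate}
\end{thm}

Until the end of Section \ref{nodef} we work under the hypotheses of Theorem \ref{structure}. We write
$$M=A\rtimes_\sigma\G=B\rtimes_\alpha\La,\qquad N=L(\G)=L(\La),$$
with $A=L^\infty(X)$ and $B=L^\infty(Y)$. Both actions are mixing, and $E_N$ restricts to $\tau$ on $A$ and on $B$. We fix a free ultrafilter $\omega$ on $\mathbb N$. Since $B\cong L^\infty(\mathbb T)$, we can also fix an orthonormal basis $(b_i)_{i\ge0}$ of $L^2(B)$ consisting of unitaries, with $b_0=1$.

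\subsection{Bimodules associated with representations}

Let $\pi$ be a unitary representation of $\G$ on a Hilbert space $V$, not necessarily separable. The space $\cH_V=L^2(M)\otimes V$ is a normal $M$-bimodule under
$$(au_g)(x\otimes\zeta)y=au_gxy\otimes\pi_g\zeta\qquad(a\in A,\ g\in\G,\ x,y\in M,\ \zeta\in V).$$
Let $e$ be the orthogonal projection onto $\cK_V=L^2(N)\otimes V$, and put $\hat\zeta=1\otimes\zeta$. The projection $e$ is $N$-bimodular. Fourier expansion over $\G$ gives, for $x\in M$ and $\xi\in\cK_V$,
\begin{gather}
\|x\hat\zeta\|=\|\hat\zeta x\|=\|x\|_2\|\zeta\|,\label{tracial}\\
e(x\xi)=E_N(x)\xi,\qquad e(\xi x)=\xi E_N(x).\label{square}
\end{gather}
From $L^2(M)=\bigoplus_iL^2(N)b_i$ we obtain
\begin{equation}\label{basis}
\cH_V=\bigoplus_{i\ge0}\cK_Vb_i,\qquad \xi=\sum_{i\ge0}e(\xi b_i^*)b_i\quad(\xi\in\cH_V).
\end{equation}

A vector $\xi$ is \emph{subtracial} if $\|x\xi\|\le\|x\|_2$ and $\|\xi x\|\le\|x\|_2$ for all $x\in M$. This property is preserved by bimodular projections and by multiplication, on either side, by contractions of $M$. It is also preserved by $e$. Indeed, with $x_0=E_N(x^*x)^{1/2}$, formula \eqref{square} gives $\|x\,e(\xi)\|=\|e(x_0\xi)\|\le\|x_0\|_2=\|x\|_2$, and the other side is similar.

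Given representations $V_n$, let $V_\omega$ be their ultraproduct; we write $V^\omega$ if all $V_n$ equal $V$. The two actions of $M$ and the projection $e$ operate entrywise on $\prod_\omega\cH_{V_n}$. The isometry
$$\cH_{V_\omega}\to\prod\nolimits_\omega\cH_{V_n},\qquad x\otimes(\zeta_n)_n\mapsto(x\otimes\zeta_n)_n,$$
commutes with $e$, with the right action, and with the left action of each $au_g$. By \eqref{tracial} it commutes with the left action of all of $M$. We thus regard $\cH_{V_\omega}$ as a sub-bimodule of $\prod_\omega\cH_{V_n}$. The orthogonal projection onto it is bimodular and commutes with $e$.

For $\xi=\sum_gu_g\otimes\zeta_g\in\cK_V$ and $F\subset\G$, put $\xi_F=\sum_{g\in F}u_g\otimes\zeta_g$. For a bounded sequence $\xi_n\in\cK_{V_n}$ we have
\begin{equation}\label{tail}
(\xi_n)_n\in\cK_{V_\omega}\iff\inf_{F\subset\G\text{ finite}}\ \lim_{n\to\omega}\|\xi_n-(\xi_n)_F\|=0.
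\end{equation}

\subsection{Central vectors}

A vector $\xi$ is \emph{$B$-central} if $b\xi=\xi b$ for all $b\in B$. The first lemma uses the mixing of $\G\ca X$.

\begin{lem}\label{tight}
Let $\xi_n\in\cH_{V_n}$ be subtracial, and assume that $\xi=(\xi_n)_n\in\prod_\omega\cH_{V_n}$ is $B$-central. Then $e(\xi)\in\cK_{V_\omega}$.
\end{lem}

\begin{proof}
Let $\mathcal S$ be the closed span of the vectors $(\eta_n)_n$ with $\eta_n\in\cK_{V_n}$ subtracial. It contains $\cK_{V_\omega}$ and $e(\xi)$. We first show that
\begin{equation}\label{compact}
e(x\eta y)\in\cK_{V_\omega}\qquad(\eta\in\mathcal S,\ x,y\in M\ominus N).
\end{equation}
If $a,a'\in A$ have trace zero, then $e(a(u_k\otimes\zeta)a')=\tau(a\sigma_k(a'))\,u_k\otimes\zeta$, and the coefficient tends to $0$ as $k\to\infty$. By \eqref{tail}, this proves \eqref{compact} for $x=u_ga$ and $y=a'u_h$. Such elements span a $\|\cdot\|_2$-dense subspace of $M\ominus N$. When $\eta$ is represented by subtracial vectors,
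$$\|x\eta y-x_0\eta y_0\|\le\|x\|\,\|y-y_0\|_2+\|x-x_0\|_2\|y_0\|.$$
Approximating first $y$ and then $x$ gives \eqref{compact}.

Now let $\eta\in\mathcal S$ be the component of $e(\xi)$ orthogonal to $\cK_{V_\omega}$. Choose a partition of unity $q_1,\dots,q_m\in B$ into projections of trace $1/m$. Since $q_j-1/m\in M\ominus N$, formulas \eqref{square} and \eqref{compact} give $\langle q_j\eta q_j,\eta\rangle=m^{-2}\|\eta\|^2$. Hence $\|\sum_jq_j\eta q_j\|^2=m^{-1}\|\eta\|^2$. As $\xi$ is $B$-central,
$$\|\eta\|^2=\langle\eta,\xi\rangle=\Big\langle\sum_jq_j\eta q_j,\xi\Big\rangle\le m^{-1/2}\|\eta\|\,\|\xi\|.$$
Letting $m\to\infty$ shows that $\eta=0$.
\end{proof}

There is no a priori reason for $e$ to preserve $B$-centrality. The second lemma, which uses the mixing of $\La\ca Y$, restores centrality after conjugation by distant elements of $\La$.

\begin{lem}\label{far}
Let $\xi\in\cH_V$ be subtracial and $B$-central, and let $\la_n\to\infty$ in $\La$. Then $(v_{\la_n}e(\xi)v_{\la_n}^*)_n$ belongs to $\cK_{V^\omega}$ and is $B$-central.
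\end{lem}

\begin{proof}
Write $v_n=v_{\la_n}$. The vectors $v_n\xi b_i^*v_n^*$ are subtracial and $B$-central. By Lemma \ref{tight},
$$\eta_i:=(v_ne(\xi b_i^*)v_n^*)_n\in\cK_{V^\omega}\qquad(i\ge0).$$
Let $R_i$ be entrywise right multiplication by $(\alpha_{\la_n}(b_i))_n$. By \eqref{basis} we have $(v_n\xi v_n^*)_n=\sum_iR_i\eta_i$; the series converges because the norms of its tails do not depend on $n$.

For $i\ge1$, mixing gives $\tau(x\alpha_{\la_n}(b_i))\to0$ for every $x\in M$. Therefore $R_i\cH_{V^\omega}\perp\cH_{V^\omega}$. So $\eta_0$ is the orthogonal projection of the $B$-central vector $(v_n\xi v_n^*)_n$ onto the sub-bimodule $\cH_{V^\omega}$, and it is $B$-central as well.
\end{proof}

\section{Representations compatible with both decompositions}\label{adm}

In this section we construct the subgroup $\Sigma$ of Theorem \ref{structure}. No deformation is involved yet.

\begin{defn}
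Let $\cZ_V$ be the space of $B$-central vectors in $\cK_V$. The representation $V$ is \emph{admissible} if $\cZ_VM$ is total in $\cH_V$. We denote by $\Sigma\lhd\G$ the intersection of the kernels of all admissible representations.
\end{defn}

The trivial representation is admissible. Note also that $v_\la\cZ_Vv_\la^*=\cZ_V$ for every $\la\in\La$.

\begin{lem}\label{formal}
Let $V$ be a unitary representation of $\G$.
\begin{enumerate}
\item For $\xi,\eta\in\cZ_V$ and $x\in M$ we have $\langle\xi x,\eta\rangle=\langle x\xi,\eta\rangle=\tau(x)\langle\xi,\eta\rangle$. In particular, the unit ball of $\cZ_V$ consists of subtracial vectors.
\item If $V$ is admissible, then $\cK_V=\bigoplus_{\la\in\La}\cZ_Vv_\la$, and $e$ maps the $B$-central vectors of $\cH_V$ into $\cZ_V$.
\item The closed span of $\cZ_VM$ is $\cH_{V_0}$ for an admissible subrepresentation $V_0\subset V$. In particular, if $\sum_gu_g\otimes\zeta_g\in\cZ_V$, then every $\zeta_g$ is fixed by $\Sigma$.
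\item Subrepresentations, direct sums and finite tensor products of admissible representations are admissible.
\end{enumerate}
\end{lem}

\begin{proof}
1. Let $\la\ne1$, and choose $b\in\mathcal U(B)$ with $\alpha_\la^{-1}(b)\ne b$. By \eqref{square},
$$\langle\xi v_\la,\eta\rangle=\langle b\xi v_\la,b\eta\rangle=\langle\xi v_\la\alpha_\la^{-1}(b)b^*,\eta\rangle=\tau(\alpha_\la^{-1}(b)b^*)\langle\xi v_\la,\eta\rangle.$$
The scalar factor differs from $1$, so $\cZ_Vv_\la=v_\la\cZ_V$ is orthogonal to $\cZ_V$. The formulas follow for $x\in N$ by normality, and then for $x\in M$ by \eqref{square}.

2. By part 1, the map $\xi\otimes x\mapsto\xi x$ is a unitary $\cZ_V\otimes L^2(M)\to\cH_V$. It is $B$-bimodular, and it identifies $e$ with $1\otimes E_N$. This gives the decomposition of $\cK_V$. Since $B$ is maximal abelian, the $B$-central vectors are those of $\cZ_V\otimes L^2(B)$, and $e$ maps them into $\cZ_V\otimes\mathbb C1$.

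3. The closed span of $\cZ_VM$ is invariant under right multiplication by $M$, under left multiplication by $B$ and by the $v_\la$, and under $e$. So the projection $z$ onto it is $M$-bimodular and commutes with $e$. Thus $z$ preserves the space of $A$-central vectors of $\cK_V$, which is $\{\hat\zeta:\zeta\in V\}$. By right modularity, $z=1\otimes z_0$ for a projection $z_0$ on $V$. Since $u_g\hat\zeta u_g^*=\widehat{\pi_g\zeta}$, the projection $z_0$ commutes with $\pi$. Take $V_0=z_0V$.

4. Only tensor products need an argument. Let $V,W$ be admissible. We use the standard isomorphism of bimodules
$$\cH_V\otimes_M\cH_W\cong\cH_W\otimes V=\cH_{W\otimes V},\qquad \hat\zeta x\otimes_M\eta\mapsto x\eta\otimes\zeta.$$
For $\eta\in\cZ_W$, the map $\xi\mapsto\xi\otimes_M\eta$ is bounded by part 1. It sends each $\hat\zeta u_g$, and hence all of $\cK_V$, into $\cK_{W\otimes V}$. It follows that $\xi\otimes_M\eta\in\cZ_{W\otimes V}$ for $\xi\in\cZ_V$ and $\eta\in\cZ_W$. Since $W$ is admissible, the closed right module generated by these vectors contains $\xi\otimes_Mx\eta y=\xi x\otimes_M\eta y$ for all $x,y\in M$. Such vectors are total.
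\end{proof}

The next lemma is the main point of this section. The finite set in its statement does not depend on the representation.

\begin{lem}\label{uniform}
For every $\ep>0$ there is a finite set $F\subset\La$ with the following property. If $V$ is admissible, $\zeta\in V$ is a unit vector, and $\hat\zeta=\sum_\la\xi_\la v_\la$ with $\xi_\la\in\cZ_V$, then $\sum_{\la\notin F}\|\xi_\la\|^2\le\ep$. Consequently, ultraproducts of admissible representations are admissible.
\end{lem}

\begin{proof}
Fix a unitary $b\in B$ of trace zero. We compute $b\hat\zeta$ in both decompositions of $M$. Let $p_m$ be the projection of $L^2(M)$ onto $\bigoplus_{i>m}L^2(N)b_i$, so that $p_m\to0$ strongly.

Write $b=\sum_ga_gu_g$ with $a_g\in A$. Then $b\hat\zeta=\sum_ga_gu_g\otimes\pi_g\zeta$. For every finite $G\subset\G$, formula \eqref{tracial} gives
$$\|(p_m\otimes1)b\hat\zeta\|\le\Big\|\sum_{g\notin G}a_gu_g\Big\|_2+\sum_{g\in G}\|p_m(a_gu_g)\|_2.$$
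Hence there is an $m$, independent of $V$ and $\zeta$, with $\|(p_m\otimes1)b\hat\zeta\|^2\le\ep/2$.

On the other hand, $b\hat\zeta=\sum_\la\xi_\la v_\la\alpha_\la^{-1}(b)$, and the vectors $\xi_\la v_\la\in\cK_V$ are mutually orthogonal. By \eqref{basis},
$$\|(p_m\otimes1)b\hat\zeta\|^2=\sum_\la\|\xi_\la\|^2\Big(1-\sum_{i\le m}|\tau(b_i^*\alpha_\la^{-1}(b))|^2\Big).$$
By mixing, the expression in parentheses is at least $1/2$ outside a finite set $F$ that depends only on $b$ and $m$. This proves the estimate.

Now let $V_n$ be admissible, let $\zeta_n\in V_n$ be unit vectors, and write $\hat\zeta_n=\sum_\la\xi_{n,\la}v_\la$. By Lemmas \ref{formal}(1) and \ref{tight}, each $(\xi_{n,\la})_n$ belongs to $\cZ_{V_\omega}$. The vector $(\hat\zeta_n)_n$ is within $\sqrt\ep$ of $\sum_{\la\in F}(\xi_{n,\la})_nv_\la$. Since $\ep$ is arbitrary, $V_\omega$ is admissible.
\end{proof}

\begin{thm}\label{kernel}
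The representation $\ell^2(\G/\Sigma)$ is admissible.
\end{thm}

\begin{proof}
We may assume $\Sigma\ne\G$. For each $g\notin\Sigma$ choose a unit vector, in an admissible representation, that is not fixed by $g$. Let $\varphi_g$ be its positive definite function. Choose $t_g>0$ with sum $1/2$ and put $\varphi=\frac12+\sum_{g\notin\Sigma}t_g\varphi_g$.

By Lemma \ref{formal}(4), $\varphi$ is the positive definite function of a unit vector $\zeta$ in an admissible representation $V$. We have $\varphi=1$ on $\Sigma$. We have $|\varphi(g)|<1$ for $g\notin\Sigma$, because $\varphi_g(g)\ne1$. So the vector $(\zeta^{\otimes n})_n\in\prod_\omega V^{\otimes n}$ has positive definite function $1_\Sigma$, and it generates a copy of $\ell^2(\G/\Sigma)$. Lemmas \ref{formal}(4) and \ref{uniform} finish the proof.
\end{proof}

We now express this in terms of algebras. Put $I=\G/\Sigma$ and
$$N_1=\ell^\infty(I)\rtimes\G\ \subset\ M_1=(A\bar\otimes\ell^\infty(I))\rtimes\G,$$
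with the trace $\Tr$ given by counting measure on $I$. Then $M_1$ is the basic construction $\langle M,e_{A\rtimes\Sigma}\rangle$, and $N_1\cong L(\Sigma)\bar\otimes\mathbb B(\ell^2(I))$. The map $x\otimes f\mapsto fx$ identifies $\cH_{\ell^2(I)}$ with $L^2(M_1)$ as $M$-bimodules, and $\cK_{\ell^2(I)}$ with $L^2(N_1)$. We write $\|\cdot\|_{\Tr}$ for the $L^2$-norm of $\Tr$.

Let $p\in N_1$ be a projection of finite trace, and let $(x_n)$ be a norm bounded sequence in $pN_1$. We shall use twice that
\begin{equation}\label{converge}
(x_n)_n\in\cK_{\ell^2(I)^\omega}\ \Longrightarrow\ x_n\text{ converges along }\omega\text{ in }\|\cdot\|_{\Tr}.
\end{equation}
Indeed, $\|1_{I\setminus J}x_n\|_{\Tr}\le\|x_n\|\,\|1_{I\setminus J}p\|_{\Tr}$ is uniformly small for large finite $J\subset I$. Together with \eqref{tail}, this places $\omega$-almost all $x_n$ arbitrarily close to a finite dimensional space.

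\begin{prop}\label{corner}
There is a nonzero projection $p\in B'\cap N_1$ of finite trace with the following properties.
\begin{enumerate}
\item $E_{N_1}(B'\cap pM_1p)=\mathbb Cp$.
\item The group $\cG$ of unitaries of $pN_1p$ that normalize $Bp$ generates $pN_1p$.
\item If $\Sigma$ is infinite, there are $\la_k\to\infty$ in $\La$ and a projection $z\in N_1$ of finite trace such that $v_{\la_k}pv_{\la_k}^*\le z$ for all $k$.
\end{enumerate}
In particular, $B\prec_MA\rtimes\Sigma$.
\end{prop}

\begin{proof}
Put $Q=B'\cap N_1$ and $\cZ=\cZ_{\ell^2(I)}$. By polar decomposition, $\cZ$ consists of the square integrable operators affiliated with $Q$. It is nonzero by Theorem \ref{kernel}, so $Q$ contains a nonzero projection $p$ of finite trace.

By Lemma \ref{formal}(1), Lemma \ref{tight} and \eqref{converge}, the operator norm unit ball of $pQ\subset\cZ$ is $\|\cdot\|_{\Tr}$-precompact. So $pQp$ is not diffuse, and after shrinking $p$ we may assume that $pQp=\mathbb Cp$. Then $xx^*\in\mathbb Cp$ for $x\in pQ$, so the two norms are proportional on $pQ$. Hence $pQ$ is finite dimensional. The central support $z$ of $p$ in $Q$ is therefore the join of finitely many projections equivalent to $p$, and $\Tr(z)<\infty$.

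Lemma \ref{formal}(2) shows that $E_{N_1}(B'\cap pM_1p)\subset pQp$, which gives 1. It also shows that the elements $w=pxv_\la p$, with $x\in Q$ and $\la\in\La$, are total in $L^2(pN_1p)$. Such an element satisfies $wb=\alpha_\la(b)w$ for $b\in B$. Thus $w^*w$ and $ww^*$ lie in $pQp=\mathbb Cp$, and $w\in\mathbb C\cG$. This proves 2.

If $\Sigma$ is infinite, then $pN_1p$ is diffuse. Each $pQv_\la p$ is finite dimensional, so $pQv_\la p\ne0$ for infinitely many $\la$. For such $\la$, the minimal projections $p$ and $v_\la pv_\la^*$ of $Q$ are equivalent. Hence $v_\la pv_\la^*\le z$.
\end{proof}

\section{Mixing actions determined by their inclusions}\label{rig}

\subsection{The subgroup $\Sigma$ admits no deformation}\label{nodef}

\begin{proof}[Proof of Theorem \ref{structure}]
By Proposition \ref{corner}, it remains to show that $\Sigma$ is not deformable. This is clear if $\Sigma$ is finite, so assume that it is infinite. Let $p,\cG,z,\la_k$ be as in that proposition. Let $\Sigma\ca^\rho(D,\tau)$ be strongly ergodic, and let $(c_t)$ be a pointwise continuous path of cocycles with $c_0=1$. We must prove that
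\begin{equation}\label{goal}
\lim_{t\to0}\ \sup_{s\in\Sigma}\|c_t(s)-\tau(c_t(s))\|_2=0.
\end{equation}

We first induce these data to $\G$. Let $o\in I$ be the trivial coset, let $r:I\to\G$ be a section with $r(o)=1$, and put $\kappa(g,i)=r(gi)^{-1}g\,r(i)\in\Sigma$. On $\tilde D=\ell^\infty(I,D)$, with the trace $\sum_i\tau(f(i))$, define an action of $\G$ and cocycles $\tilde c_t$ by
$$(g\cdot f)(gi)=\rho_{\kappa(g,i)}(f(i)),\qquad \tilde c_t(g)(gi)=c_t(\kappa(g,i)).$$
Since $\Sigma$ is normal, it preserves each summand $1_{\{i\}}\tilde D\cong D$. It acts there by $s\mapsto\rho_{r(i)^{-1}sr(i)}$, hence strongly ergodically. Set
$$\tilde N=\tilde D\rtimes\G\ \subset\ \tilde M=(A\bar\otimes\tilde D)\rtimes\G.$$
These algebras contain $N_1$ and $M_1$ respectively, with compatible traces. With $V=L^2(\tilde D)$, the map $x\otimes f\mapsto fx$ identifies $\cH_V$ with $L^2(\tilde M)$ and $e$ with $E_{\tilde N}$.

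Let $\beta_t:M_1\to\tilde M$ be the trace preserving normal embedding that is the identity on $A\bar\otimes\ell^\infty(I)$ and sends $u_g$ to $\tilde c_t(g)u_g$. Then $\beta_0$ is the inclusion and $\beta_t(N_1)\subset\tilde N$. For square integrable $x\in M_1$, the map $t\mapsto\beta_t(x)$ is $\|\cdot\|_{\Tr}$-continuous, since this holds on the total set of elements $1_{\{i\}}au_g$.

Finally, put $\tau_p=\Tr(p)^{-1}\Tr$ and consider the tracial algebras
$$P=p\tilde Mp,\qquad P_0=p\tilde Np,\qquad C=(Bp)'\cap P^\omega.$$

\begin{claim}\label{orth}
We have $E_C(y)=\tau_p(y)p$ for all $y\in P_0^\omega$. In particular, $C\cap P_0^\omega=\mathbb Cp$.
\end{claim}

\noindent\emph{Proof of Claim \ref{orth}.} By taking adjoints, it suffices to show that $E_{P_0^\omega}(C)=\mathbb Cp$. Let $x=(x_n)_n\in C$, with $x_n\in P$ contractions, and put $y_n=E_{\tilde N}(x_n)$.

By Lemma \ref{formal}(1), the vector $\Tr(p)^{-1/2}p$ is subtracial. As $x_n=px_np$, so is each $\Tr(p)^{-1/2}x_n$. Lemma \ref{tight} gives $(y_n)_n\in\cK_{V^\omega}$. Let $\xi$ be the orthogonal projection of $(x_n)_n$ onto $\cH_{V^\omega}$. It is a $B$-central multiple of a subtracial vector, and $e(\xi)=(y_n)_n$.

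We apply Lemma \ref{far} to $\xi$ and $(\la_k)$. It shows that the double sequence
$$y_{k,n}=v_{\la_k}y_nv_{\la_k}^*=\sum_gf_{k,n,g}u_g,\qquad f_{k,n,g}\in\tilde D,\quad\|f_{k,n,g}\|\le1,$$
represents an element of $\cZ_{(V^\omega)^\omega}$. Write $\lim$ for $\lim_{k\to\omega}\lim_{n\to\omega}$. By Lemma \ref{formal}(3),
$$\lim\|s\cdot f_{k,n,g}-f_{k,n,g}\|_{\Tr}=0\qquad(s\in\Sigma,\ g\in\G).$$
Strong ergodicity now gives
\begin{equation}\label{scalar}
\lim\|f_{k,n,g}(i)-\tau(f_{k,n,g}(i))\|_2=0\qquad(g\in\G,\ i\in I).
\end{equation}

Up to an arbitrarily small error, only finitely many pairs $(g,i)$ matter in this limit. For $g$ this follows from \eqref{tail}. For $i$ it follows from $y_{k,n}=zy_{k,n}$, which gives $\|1_{I\setminus J}y_{k,n}\|_{\Tr}\le\|1_{I\setminus J}z\|_{\Tr}$ for all $J\subset I$. So \eqref{scalar} implies that $\lim\|y_{k,n}-E_{N_1}(y_{k,n})\|_{\Tr}=0$. This norm does not depend on $k$, because $v_{\la_k}\in N_1$. Hence
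$$\lim_{n\to\omega}\|y_n-E_{N_1}(x_n)\|_{\Tr}=0.$$

By \eqref{tail} and \eqref{converge}, the sequence $E_{N_1}(x_n)$ converges along $\omega$ in $\|\cdot\|_{\Tr}$. Its limit is $E_{N_1}(x_\infty)$, where $x_\infty\in B'\cap pM_1p$ is the weak limit of $E_{M_1}(x_n)$. By Proposition \ref{corner}(1), this limit lies in $\mathbb Cp$. \hfill$\blacksquare$

\begin{claim}\label{gap}
$\displaystyle\lim_{t\to0}\ \inf_{w\in\cG}|\tau_p(\beta_t(w)w^*)|=1$.
\end{claim}

\noindent\emph{Proof of Claim \ref{gap}.} For fixed $w$, the quantity $|\tau_p(\beta_t(w)w^*)|$ is continuous in $t$, is at most $1$, and equals $1$ at $t=0$. If the claim fails, the intermediate value theorem provides $\theta\in(0,1)$, $t_n\to0$ and $w_n\in\cG$ with $|\tau_p(\beta_{t_n}(w_n)w_n^*)|=\theta$ for all $n$.

Since $\|\beta_{t_n}(p)-p\|_{\Tr}\to0$, the formula $\beta((x_n)_n)=(p\beta_{t_n}(x_n)p)_n$ defines a unital $\ast$-homomorphism $(pM_1p)^\omega\to P^\omega$. It is the identity on $pM_1p$. Put $w=(w_n)_n$ and $w'=\beta(w)$. These are unitaries of $P_0^\omega$ with $|\tau_p(w'w^*)|=\theta$.

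Let $b\in Bp$. Then $wbw^*\in(Bp)^\omega$ commutes with $Bp$. Applying $\beta$, we see that $w'bw'^*$ commutes with $Bp$ too. Thus both elements belong to $C$. We apply $E_C$ to the identity
$$(w'bw'^*)(w'w^*)=(w'w^*)(wbw^*).$$
By Claim \ref{orth}, the result is $\tau_p(w'w^*)(w'bw'^*-wbw^*)=0$. Since $\theta\ne0$, we conclude that $w^*w'\in C\cap P_0^\omega=\mathbb Cp$. This forces $\theta=1$, a contradiction. \hfill$\blacksquare$

\medskip
For square integrable $x\in N_1$, put $d_t(x)=\|\beta_t(x)-E_{N_1}(\beta_t(x))\|_{\Tr}$.

\begin{claim}\label{ball}
As $t\to0$, the function $d_t$ tends to $0$ uniformly on the unit ball of $pN_1p$.
\end{claim}

\noindent\emph{Proof of Claim \ref{ball}.} The inclusion $N_1\subset\tilde N$ is the tensor product of $L(\Sigma)\subset D\rtimes\Sigma$ with $\mathbb B(\ell^2(I))$. Let $f$ be its Jones projection, and let $\|\cdot\|_f$ be the $L^2$-norm for the canonical trace of $\langle\tilde N,f\rangle$. Thus $\|xf\|_f=\|fx\|_f=\|x\|_{\Tr}$ for $x\in\tilde N$.

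Fix $\ep>0$. By Claim \ref{gap}, for small $t$ every $\beta_t(w)$ with $w\in\cG$ is within $\ep$ of $\mathbb Tw$ in $\|\cdot\|_{\Tr}$. Since $wfw^*=pf$, we obtain
$$\|\beta_t(w)f\beta_t(w)^*-pf\|_f\le2\ep\qquad(w\in\cG).$$
Let $S$ be the element of least norm in the $\|\cdot\|_f$-closed convex hull of the operators $\beta_t(w)f\beta_t(w)^*$. Then $\|S-pf\|_f\le2\ep$ and $S$ commutes with $\beta_t(\cG)$. By Proposition \ref{corner}(2), it commutes with $\beta_t(pN_1p)$.

For a contraction $x\in pN_1p$ we therefore have $\|\beta_t(x)pf-pf\beta_t(x)\|_f\le4\ep$. Multiplying on the left by $1-f$ gives $\|\beta_t(x)p-E_{N_1}(\beta_t(x)p)\|_{\Tr}\le4\ep$. Hence $d_t(x)\le4\ep+\|\beta_t(p)-p\|_{\Tr}$. \hfill$\blacksquare$

\medskip
We can now prove \eqref{goal}. The projection $1_{\{o\}}$ has central support $1$ in $N_1$, and its corner is the finite algebra $L(\Sigma)1_{\{o\}}$. By comparison of projections, there are a nonzero central projection $z_0\in L(\Sigma)$ and partial isometries $m_1,\dots,m_l\in N_1p$ such that $q:=z_01_{\{o\}}=\sum_jm_jm_j^*$. For $s\in\Sigma$ we have
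$$u_sq=\sum_{j,j'}m_j(m_j^*u_sm_{j'})m_{j'}^*,$$
where each $m_j^*u_sm_{j'}$ is a contraction in $pN_1p$. Since $\|\beta_t(m_j)-m_j\|_{\Tr}\to0$, Claim \ref{ball} gives $\sup_sd_t(u_sq)\to0$.

On the other hand, $\beta_t(u_sq)=\tilde c_t(s)u_s\beta_t(q)$ is within $\|\beta_t(q)-q\|_{\Tr}$ of $\tilde c_t(s)u_sq$. Since $\tilde c_t(s)(o)=c_t(s)$, the distance from the latter element to $L^2(N_1)$ is $\|c_t(s)-\tau(c_t(s))\|_2\,\|z_0\|_2$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Identify the two factors by means of $\Theta$, and let $\Sigma$ be given by Theorem \ref{structure}. Since $\G\in\cD$, the group $\Sigma$ is trivial. Thus $L^\infty(Y)\prec_ML^\infty(X)$, and Theorems \ref{popa} and \ref{cd}(2) give the conclusion.
\end{proof}

\subsection{Applications to concrete classes of groups}

A group with a deformable quotient is deformable. The following proposition gives two direct sources of deformations.

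\begin{prop}\label{sources}
A countable group $\Sigma$ is deformable in each of the following cases.
\begin{enumerate}
\item $\Sigma$ has an unbounded $1$-cocycle $b$ into a nonamenable orthogonal representation $\pi$.
\item There are a finite index normal subgroup $\Sigma_0\lhd\Sigma$ and a homomorphism $\phi:\Sigma_0\to\mathbb R$ that is not invariant under conjugation by $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
1. Let $\Sigma\ca D$ be the Gaussian action of $\pi$; see \cite{PS09}. The algebra $D$ is generated by unitaries $W(\xi)$ with $W(\xi+\eta)=W(\xi)W(\eta)$, $\tau(W(\xi))=e^{-\|\xi\|^2}$ and $\rho_s(W(\xi))=W(\pi_s\xi)$. The representation on $L^2(D)\ominus\mathbb C$ is contained in the complexification of $\pi\otimes\bigoplus_{n\ge0}\pi^{\otimes n}$. As $\pi$ is nonamenable, it has no almost invariant vectors \cite{Be90}, so the action is strongly ergodic. The cocycles $c_t(s)=W(tb(s))$ satisfy $\inf_s\tau(c_t(s))=0$ for every $t>0$.

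2. Let $D=\ell^\infty(\Sigma/\Sigma_0)$, and let $c_t$ be the cocycle induced from the character $e^{\mathrm it\phi}$ of $\Sigma_0$. For $s\in\Sigma_0$ we have $c_t(s)(g\Sigma_0)=e^{\mathrm it\phi(g^{-1}sg)}$. Choose $s\in\Sigma_0$ and $g\in\Sigma$ with $\phi(g^{-1}sg)\ne\phi(s)$. For every small $t>0$ there is an $n$ such that the values of $c_t(s^n)$ at $\Sigma_0$ and at $g\Sigma_0$ are at distance at least $1$. The distance from $c_t(s^n)$ to the scalars is then at least $(2[\Sigma:\Sigma_0])^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
Throughout, $\Sigma$ denotes a nontrivial normal subgroup of $\G$. Suppose that $K\lhd\G$ and that $K,\G/K\in\cD$. Then $\Sigma$ is either normal in $K$ or maps onto a nontrivial normal subgroup of $\G/K$, so it is deformable. If $\G$ is residually in $\cD$, then $\Sigma$ has nontrivial image in some quotient belonging to $\cD$, and again it is deformable. Both operations preserve the icc property.

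1. The group $\Sigma$ fixes no point of the tree: its fixed subtree would be $\G$-invariant, contradicting minimality and faithfulness. Hence at most two ends have finite $\Sigma$-orbit. The set of such ends is $\G$-invariant, so by our assumptions it is empty. By the classification of actions on trees, $\Sigma$ contains a nonabelian free group acting freely. So the representation of $\Sigma$ on $\ell^2$ of the oriented edges is nonamenable. The usual geodesic cocycle into it is unbounded, and Proposition \ref{sources}(1) applies. Also, $\G$ has no nontrivial amenable normal subgroup, so it is icc.

2. The group $T$ is infinite and simple \cite{CFP96}, so it is icc and $\Sigma=T$. Let $E$ be the set of dyadic points of the circle. An invariant mean on $E$ would give a $T$-invariant probability measure on the circle, and there is none. Thus $\ell^2(E)$ is nonamenable. The formula
$$b(g)(x)=\log_2\frac{(g^{-1})'_+(x)}{(g^{-1})'_-(x)}$$
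defines a cocycle into $\ell^2(E)$. It is unbounded, since $\|b(g)\|^2$ is at least the number of break points of $g$.

3. There is an unbounded cocycle $\G\to\ell^2_{\mathbb R}(\G)$ \cite{PT07}, and the infinite normal subgroup $\Sigma$ is nonamenable \cite{CG86}. If the cocycle were bounded on $\Sigma$, the associated affine action of $\Sigma$ would have a unique fixed point, which $\G$ would then fix. So Proposition \ref{sources}(1) applies.

4. An element with finite conjugacy class centralizes a finite index subgroup, so it acts trivially on every $\operatorname{Hom}(\G_0,\mathbb R)$. Hence $\G$ is icc. Let $1\ne g\in\Sigma$. Choose $\G_0$ and $\phi\in\operatorname{Hom}(\G_0,\mathbb R)$ with $(L-1)\phi\ne0$, where $L\phi=\phi\circ\operatorname{Ad}g$. The operator $L$ has finite order, so $(L-1)^2\phi\ne0$. This means that $(L-1)\phi$ is nonzero on some commutator $ghg^{-1}h^{-1}$ with $h\in\G_0$. That commutator lies in $\Sigma\cap\G_0$, so Proposition \ref{sources}(2) applies with $\Sigma_0=\Sigma\cap\G_0$.

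Finally, let $\G$ be the Basilica group. It acts on the rooted binary tree and is generated by $a=(1,b)$ and $b=(1,a)\epsilon$, where $\epsilon$ exchanges the two subtrees. By \cite{GZ02}, $\G/[\G,\G]$ is free abelian on $a,b$, and $[\G,\G]$ contains $[\G,\G]\times[\G,\G]$ acting on the two subtrees. Let $g\ne1$ move a vertex $v$ of level $n$. There is $h\in\G$ that acts as $[a,b]$ below $v$ and trivially elsewhere. It lies in the stabilizer $\G_0$ of level $n+1$. For $k\in\G_0$, let $\phi(k)$ be the exponent sum of $b$ in the section of $k$ at a fixed child of $v$. The two sections of $[a,b]$ are conjugate to $b$ and $b^{-1}$. Hence $\phi(h)=\pm1$, while $\phi(ghg^{-1})=0$.
\end{proof}

\noindent{\bf Final remarks.} Weak mixing does not suffice for the conclusion of Theorem \ref{main}. Let $\mathbb F_2\ca X_0$ be a Bernoulli action, and let $\G=\bigoplus_{\mathbb N}\mathbb F_2\in\cD$ act coordinatewise on $X=X_0^{\mathbb N}$. This action is free and weakly mixing. Choose $h\in\mathbb F_2$ and a unitary $w\in L(\mathbb F_2)$ such that $wu_hw^*$ is not a multiple of a group unitary. Its largest Fourier coefficient then has modulus $\theta<1$.

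The automorphism $\Theta=\bigotimes_{\mathbb N}\operatorname{Ad}w$ of $L^\infty(X)\rtimes\G$ preserves $L(\G)$. If $g_n\in\G$ has $n$ coordinates equal to $h$ and the others trivial, the largest Fourier coefficient of $\Theta(u_{g_n})$ has modulus $\theta^n\to0$. For a fixed unitary $y\in L(\G)$, on the other hand, the elements $y^*u_gy$ are uniformly approximable by sums with a bounded number of terms. Their largest coefficients are therefore bounded below. So $\Theta$ does not have the form given in Theorem \ref{main}. By Theorem \ref{cd}(2), the Cartan subalgebras $L^\infty(X)$ and $\Theta(L^\infty(X))$ are not unitarily conjugate.

\end{document}
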